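\documentclass[12pt]{article}
\usepackage[scale=0.75]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\TM}{\mathbb{T}}
\newcommand{\h}{\hbar}
\newcommand{\ep}{\epsilon}
\newcommand{\ham}[1]{\mathcal{X}_{#1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\title{Periodic Tori, Mean Actions,\\ and the Spectral Rigidity of Complete Integrability}
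\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  This article shows that complete integrability can be detected, locally, from the spectrum of a single operator. Consider a semiclassical operator with $n\geq 2$ degrees of freedom whose principal symbol $H$ is non-degenerate and of toric type on an energy shell. If a second operator has the same eigenvalues modulo $o(\h^{(n+1)/2})$ and a principal symbol close to $H$, then this symbol is conjugate to $H$ by a smooth symplectomorphism. In particular it is integrable, with the same rotation numbers. We assume no commuting operator, no labelling of the eigenvalues, and no isospectral path. With two degrees of freedom, a localized version allows arbitrary singularities elsewhere in the energy level. The results are applied to the spherical pendulum and to surfaces of revolution.
\end{abstract}

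\begin{footnotesize}
  \noindent\textbf{MS Classification :} 58J53, 58J50, 81Q20, 37J35, 37J40.
\end{footnotesize}

\tableofcontents

\section{Introduction}

\subsection{Motivations and aims}

Let $H$ be a completely integrable Hamiltonian with $n$ degrees of freedom. Near a Liouville torus it is a function $g(I)$ of the action variables, and the direction of $\omega=\nabla g$ is the rotation number of the torus. For a quantum integrable system with vanishing subprincipal symbols, the corresponding eigenvalues of the Hamiltonian obey the Bohr-Sommerfeld rule
\begin{equation}\label{equ:bs}
  E_k(\h)=g(\h(k+\vartheta))+O(\h^2),\qquad k\in\ZM^n,
\end{equation}
where $4\vartheta$ is the Maslov class. Dauge, Hall and V\~u Ng\d{o}c~\cite{DHV} showed how to label the \emph{joint} spectrum of such a system when $n=2$, and how to recover the rotation number from it. For toric and simple semitoric systems, the joint spectrum determines the whole classical system~\cite{CPV,LV}.

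These results take integrability for granted, since the data come from $n$ commuting operators. Yet the question that opens~\cite{DHV} concerns the spectrum of one operator, and its authors point to near-integrable systems as a field of application. A typical perturbation of $H$ is not integrable: its rational tori break up. One is thus led to ask for a converse to the Bohr-Sommerfeld rule:
\begin{quote}
  If an operator has the spectrum of an integrable Hamiltonian, must its classical limit be integrable, with the same rotation numbers?
\end{quote}
Some restriction is needed, because Schueth~\cite{schueth} found two isospectral nilmanifolds only one of which has an integrable geodesic flow. Our goal is to give a positive answer in a full neighborhood of a non-degenerate integrable system of toric type, in any dimension.

The question has a history. Zelditch~\cite{Z98} proved that generic simple analytic surfaces of revolution are spectrally determined within their class, and asked what can be said of an arbitrary metric isospectral to one of them. An argument of Forni and Zelditch, sketched in~\cite[Section 8.2]{Z04}, gives a continuous foliation by invariant tori, under hypotheses on the length spectrum of the unknown metric. Hezari and Zelditch~\cite{HZ} deduced the existence of rational caustics from the spectrum for nearly circular billiards, and so determined ellipses of small eccentricity; see~\cite{koval} for local results near other ellipses.

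For more general systems, the results known to us concern deformations. Popov and Topalov~\cite{PT} proved that Birkhoff normal forms of KAM tori are constant along isospectral deformations. They obtained infinitesimal rigidity of Liouville billiards, and singled out the passage from infinitesimal to actual rigidity as a hard problem. Henheik, Kaloshin, Li and Vig~\cite{HKLV} proved rigidity theorems for special conformal deformations of Liouville tori. For general isospectral deformations they show that rational tori of bounded period persist, for a range of the parameter which depends on the bound. In our result the isospectral operator need not be joined to the integrable one by an isospectral path, one neighborhood serves for all periods, and the outcome is a smooth conjugacy.

\subsection{Outline and sketch of results}

Section~\ref{sec:classical} is classical and Section~\ref{sec:quantum} is quantum.

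In Section~\ref{sec:classical} we attach two numbers to each invariant torus: its energy and its \emph{mean action} $I\cdot\omega$. A \emph{toric window} is a rectangle in the plane of these two numbers above which $H$ is invariant under an action of $\TM^n$. The basic example is a whole energy shell of toric type. We introduce a non-degeneracy condition, made of a twist condition and two Diophantine conditions, and prove that the latter hold almost surely (Proposition~\ref{prop:generic}). We then solve the cohomological equation approximately.

Section~\ref{sec:quantum} contains the main result, Theorem~\ref{theo:main}. For a non-degenerate toric energy shell it reads as follows. Let $\hat H$ quantize $H$, and let $P$ be any selfadjoint semiclassical operator whose principal symbol $p$ is close to $H$ in a fixed $C^r$ norm. Then
\[
  \operatorname{Spec}P=\operatorname{Spec}\hat H+o(\h^{(n+1)/2})
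  \quad\Longrightarrow\quad p\circ\Psi=H
\]
on a slightly smaller shell, for a smooth symplectomorphism $\Psi$. For $n=2$ the hypothesis tolerates the error $O(\h^2)$ of~\eqref{equ:bs}. We apply the theorem to two-degree of freedom systems with arbitrary singularities (Corollary~\ref{coro:two}), to the spherical pendulum (Corollary~\ref{coro:pendulum}), and to surfaces of revolution (Corollary~\ref{coro:revolution}). No arithmetic hypothesis is needed in the first two cases.

The proof rests on an extremal property. An unbroken periodic torus contributes to the trace formula the largest amplitude that a nearby Hamiltonian can produce, up to a small relative error. If $p-H$ has size $\ep$, isospectrality therefore forces its integrals over the periodic orbits of $H$ to be much smaller than $\ep$, for periods up to a small power of $1/\ep$. A canonical transformation then improves $\ep$ without changing the spectrum, and we repeat the argument with longer periods.

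Several ingredients are borrowed. The contribution of an unbroken torus is due to Berry and Tabor~\cite{BT} and Colin de Verdi\`ere~\cite{CdV80}. A broken torus is represented by one oscillatory integral, as in~\cite{HZ,HKLV}. Combining a superlinear bound on periodic integrals with interpolation is the strategy of Guillarmou and Lefeuvre~\cite{GL} for the marked length spectrum of Anosov manifolds. The iteration is of Nash-Moser type; schemes in which the resonant terms vanish by hypothesis appear in~\cite{dLS}. Isolating a torus by a time average is a device of~\cite{HSV}.

\section{The Classical Rigidity Problem}\label{sec:classical}

Let $X$ be $\RM^n$ or a closed manifold of dimension $n\geq2$, and let $H\in C^\infty(T^*X;\RM)$ be proper. We write $\ham{p}$ and $\phi^t_p$ for the Hamiltonian vector field and flow of a function $p$, and $\TM^n=(\RM/2\pi\ZM)^n$. Distances and norms refer to a fixed Riemannian metric on $T^*X$. Constants $C,c>0$ may change from line to line and depend only on the unperturbed data. Constants $C_s$ depend on $s$ as well.

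\subsection{Toric windows}

Given a 1-form $\alpha$ on $T^*X$ such that $\alpha-\xi\,dx$ is exact, set
\[
  G_p:=(p,\alpha(\ham p)):T^*X\to\RM^2,\qquad G:=G_H.
\]
The average of $\alpha(\ham p)$ along a closed orbit of $p$ is the quotient of its action $\oint\xi\,dx$ by its period. We call it the mean action.

\begin{defi}
  A compact rectangle $B=\cE\times\cL\subset\RM^2$ is a \emph{toric window} for $H$ if $\cE$ consists of regular values of $H$ and, for some choice of $\alpha$, the set $M:=G^{-1}(B)$ has a neighborhood $\cO$ with a smooth $\TM^n$-action, effective on each component, that preserves $\alpha$ and $H$.
\end{defi}

Nothing is required of the dynamics outside $\cO$. The generators of the action are $Y_j=\ham{I_j}$, where $I_j=\alpha(Y_j)$. By the local normal form of toric actions~\cite{delzant}, $M$ is covered by finitely many invariant symplectic charts, which are open subsets of spaces $T^*\TM^{n_0}\times\mathbb{C}^{n-n_0}$. In each of them, after a change of basis of $\ZM^n$, the action is standard and
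\[
  I=\bigl(\xi_1,\dots,\xi_{n_0},\tfrac12|\zeta_1|^2,\dots,\tfrac12|\zeta_{n-n_0}|^2\bigr),\qquad H=g(I)
\]
with $g$ smooth. The frequency $\omega=\nabla g(I)$ is a smooth invariant map, and
\begin{equation}\label{equ:flow}
  G=(g(I),I\cdot\omega),\qquad \phi_H^t(z)=(t\omega(z))\cdot z,\qquad \norm{d\phi^t_H}\leq C(1+|t|).
\end{equation}

Let $\cS$ be the set where the action is not free. It is locally a finite union of submanifolds of codimension two. If $\dist(z,\cS)\geq\ell$, then $I(z)$ is at distance at least $c\ell^2$ from the walls $\{\zeta_j=0\}$ in action space. Near such a point, polar coordinates give action-angle variables, and the change of coordinates and its inverse are $O(\ell^{-C})$ in $C^4$. Two orbits of a chart with actions $I,I'$ are within distance $C|I-I'|^{1/2}$.

There are two main sources of toric windows. A \emph{leaf} of an integrable system is a connected component of a fiber of its momentum map.

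\begin{lemm}\label{lemm:windows}
  \begin{enumerate}
  \item Let $\cE$ be a compact interval of regular values. Assume that a neighborhood of $H^{-1}(\cE)$ carries a Hamiltonian $\TM^n$-action, effective on each component, that preserves $H$. Then, for $\cL$ large, $\cE\times\cL$ is a toric window with $M=H^{-1}(\cE)$.
  \item Let $H$ be completely integrable, $E$ a regular value, $\Lambda_1,\dots,\Lambda_l$ Liouville tori in $H^{-1}(E)$, and $\sigma\in\RM$. Assume that $\int\xi\cdot\partial_\xi H\,d\mu\neq\sigma$ for every invariant probability measure $\mu$ carried by any other leaf in $H^{-1}(E)$. Then every small rectangle centered at $(E,\sigma)$ is a toric window, with $M$ in a prescribed neighborhood of $\bigcup\Lambda_i$.
  \end{enumerate}
\end{lemm}
\begin{proof}
  1. The average of $\xi\,dx$ over a Hamiltonian torus action differs from $\xi\,dx$ by an exact form. Cut off a primitive of this form outside a smaller neighborhood of the shell.

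  2. Let $\alpha_T$ be the average of $(\phi^t_H)^*(\xi\,dx)$ over $0\leq t\leq T$. Then $\alpha_T-\xi\,dx$ is exact, and $\sigma_T:=\alpha_T(\ham H)$ is the time average of $\xi\cdot\partial_\xi H$. On any other leaf in $H^{-1}(E)$, the means of the invariant measures form a compact interval on one side of $\sigma$. Limits of empirical measures are invariant, so some $\sigma_{T_0}$ lies strictly on this side on the whole leaf, and hence on an invariant neighborhood of it. There, $|\sigma_T-\sigma|$ is bounded below for all large $T$.

  Let $\cO$ be a union of small action-angle neighborhoods of the $\Lambda_i$. By compactness, $|\sigma_T-\sigma|\geq c$ on $H^{-1}(E)\setminus\cO$ for all large $T$. Near $\overline\cO$ write $\xi\,dx=I\,d\theta+dv$, and let $v_T$ be the time average of $v$. Then $\alpha_T-dv_T$ is $\TM^n$-invariant, and $\ham Hv_T=O(1/T)$. Take $\alpha=\alpha_T-d(\chi(I)v_T)$, where $\chi=1$ on $\cO$ and $T$ is large. It is invariant on $\cO$, and $G\neq(E,\sigma)$ outside $\cO$. Since $G$ is proper, the claim follows.
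\end{proof}

For a function $f$ on $\cO$ and $k\in\ZM^n$, we put
\[
  f_k(z)=\frac1{(2\pi)^n}\int_{\TM^n}f(\theta\cdot z)e^{-ik\cdot\theta}d\theta,\qquad Z_k=\{z\in M;\ k\cdot\omega(z)=0\}.
\]
Thus $\ham Hf_k=i(k\cdot\omega)f_k$, and $Z_0=M$. For a rectangle $B_*$, we denote by $B_*[a]$ the rectangle obtained by moving each side inwards by $a$.

\subsection{Periodic tori and non-degeneracy}

Let $\cD=\begin{pmatrix}g''&\omega\\ {}^t\omega&0\end{pmatrix}$. A \emph{periodic torus} is a pair $(\Lambda,T)$, where $\Lambda\subset M$ is a free orbit, $T>0$, and $m:=T\omega(\Lambda)/2\pi\in\ZM^n$. Note that $m\neq0$, so $T\geq c$. Its \emph{phase} is
\[
  \nu(\Lambda,T)=\exp\bigl(-2i\pi\,m\cdot\vartheta-\tfrac{i\pi}4\operatorname{sgn}\cD(\Lambda)\bigr),
\]
where $4\vartheta$ is the Maslov class of $\Lambda$ and $\operatorname{sgn}$ is the signature. Two periodic tori exchanged by a diffeomorphism of $X$ that preserves $H$ have the same phase.

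For a large integer $R$, we call $(\Lambda,T)$ an \emph{$R$-torus} if $T\leq R$ and $\dist(\Lambda,\cS)\geq1/R$.

\begin{defi}\label{defi:nd}
  The toric window $B$ is \emph{non-degenerate} if, for some $\tau\geq1$, the following holds.
  \begin{itemize}
  \item[\textup{(N1)}] $\det\cD\neq0$ on $M$.
  \item[\textup{(N2)}] $|k\cdot\omega|+|d(k\cdot\omega)|\geq\tau^{-1}|k|^{-\tau}$ on $M$, for all $k\in\ZM^n\setminus\{0\}$.
  \item[\textup{(N3)}] For all large $R$ and every $R$-torus $(\Lambda,T)$, each $z\in M$ such that
    \[
      |G(z)-G(\Lambda)|+\dist(\phi^T_H(z),z)\leq R^{-\tau}
    \]
    lies within $R^{-3}$ of a twin of $\Lambda$.
  \end{itemize}
  Here a \emph{twin} is a periodic torus $(\Lambda',T)$ with the same period, the same value of $G$ and the same phase as $(\Lambda,T)$, and with $\dist(\Lambda',\cS)\geq1/(\tau R)$. The torus $\Lambda$ is a twin of itself.
\end{defi}

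Condition (N1) is the isoenergetic twist condition. It gives $|k\cdot\omega|+|g''k|\geq c|k|$, and hence implies (N2) away from $\cS$. Condition (N3) is a quantitative form of the simplicity of the length spectrum, which allows for symmetries. All three conditions bear on $H$ only.

For example, let $H=|\xi|^2$ on $T^*\TM^n$ and $\cE\subset(0,\infty)$. A point as in (N3) satisfies $T\xi=\pi m'+O(R^{-\tau})$ with $m'\in\ZM^n$. For large $\tau$ the integers $|m|^2$ and $|m'|^2$ must be equal. All phases agree, so the shell is non-degenerate.

The next lemma says that periodic tori fill the resonant sets at a polynomial rate.

\begin{lemm}\label{lemm:dense}
  Assume \textup{(N1)} and \textup{(N2)}. If $R$ is large and $|k|\leq R^{1/(6\tau+6)}$, then each $z\in Z_k$ with $G(z)\in B[R^{-1/6}]$ lies within $2R^{-1/5}$ of an $R$-torus contained in $Z_k$.
\end{lemm}
\begin{proof}
  Let $\ell=R^{-1/5}$. Suppose $k\neq0$. The second derivatives of $k\cdot\omega$ are $O(|k|)$, and $\ell|k|^{\tau+1}$ is small. By (N2), in the ball $B(z,\ell)$ the set $Z_k$ is a hypersurface which is a graph of slope at most one. Its area is at least $c\ell^{2n-1}$. The $\kappa\ell$-neighborhood of $\cS$ in this ball is covered by $C\kappa^{2-2n}$ balls of radius $\kappa\ell$, so it meets $Z_k$ in area at most $C\kappa\ell^{2n-1}$. Hence there is $z_1\in Z_k\cap B(z,\ell)$ with $\dist(z_1,\cS)\geq c\ell$. This is also clear when $k=0$.

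  The lattice $k^\perp\cap\ZM^n$ has covering radius at most $C(1+|k|)$ in $k^\perp$; for $k\neq0$, use the vectors $k_ie_j-k_je_i$. Choose $m$ in this lattice with
  \[
    |4\pi m/R-\omega(z_1)|\leq C(1+|k|)/R\leq C\ell^4.
  \]
  By (N1), the map $(I,t)\mapsto(t\omega(I),g(I))$ is a local diffeomorphism near $t=1$, with uniform bounds. We may thus solve $t\omega(I)=4\pi m/R$ and $g(I)=H(z_1)$, with $|I-I(z_1)|+|t-1|\leq C\ell^4$. The orbit with action $I$ lies in $Z_k$, is within $C\ell^2$ of $z_1$, and has period $tR/2\leq R$.
\end{proof}

\subsection{Genericity}

\begin{prop}\label{prop:generic}
  Let $B$ be a toric window satisfying \textup{(N1)}. Assume that $\cO$ has finitely many components and that $I$ separates the orbits of each of them. Let $\mathcal V$ be the space of functions that are polynomials of degree at most $3$ in $I$ on each component, multiplied by a fixed invariant cutoff equal to $1$ near $M$. Then, for $a>0$ and almost every small $v\in\mathcal V$, the rectangle $B[a]$ is a non-degenerate toric window for $H+v$.
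\end{prop}
\begin{proof}
  For small $v$ we have $G_{H+v}^{-1}(B[a])\subset M$, and (N1) persists. In this proof $g$, $\omega$ and $G$ refer to $H+v$. We use the following principle. Let $\mathcal Y$ be covered by $A\eta^{-d}$ balls of radius $\eta$ centered in $\mathcal Y$. Let $\Theta(y,v)\in\RM^{d+1}$ be $A$-Lipschitz in $y$ and affine in $v$, with a linear part that has a right inverse of norm at most $A$. Then
  \begin{equation}\label{equ:net}
    \operatorname{meas}\bigl\{|v|\leq1;\ \inf_{y\in\mathcal Y}|\Theta(y,v)|\leq A\eta\bigr\}\leq CA^C\eta.
  \end{equation}
  Indeed, each center accounts for a set of measure at most $C(A^2\eta)^{d+1}$.

  Given $z\in M$, set to zero those of its chart coordinates $\zeta_j$ with $|\zeta_j|\leq\eta$. The action $I'$ of the resulting point lies in a face $F$, that is, a coordinate subspace of some dimension $d\leq n$.

  If $|k\cdot\omega|+|d(k\cdot\omega)|\leq\eta^2$ at $z$, then $k\cdot\omega$ and its gradient along $F$ are $O(|k|\eta)$ at $I'$. These are $d+1$ conditions on $I'\in F$, and quadratic polynomials provide a bounded right inverse. By~\eqref{equ:net}, this occurs for a set of $v$ of measure at most $C|k|^C\eta$. Take $\eta^2=\gamma|k|^{-\tau}$ with $\tau$ large, sum over $k$, and let $\gamma\to0$. This proves that (N2) holds almost surely.

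  Now let $(\Lambda,T)$ be an $R$-torus with action $I$. Let $z$ satisfy the inequality of (N3), with $R^{-\tau}=\eta^2$, and assume $\dist(z,\Lambda)>R^{-3}$. After time $T$, the $d$ angles that survive on $F$ return to within $O(\eta)$. Hence, for some $m\neq0$ and $m'\in\ZM^d$ of size $O(R)$,
  \[
    \Theta:=\bigl(T\nabla g(I)-2\pi m,\ T\nabla_Fg(I')-2\pi m',\ g(I)-g(I')\bigr)=O(R\eta).
  \]
  Comparing mean actions gives $m\cdot I-m'\cdot I'=O(R\eta)$. Moreover, either $z$ and $\Lambda$ lie in different components, or $|I-I'|\geq cR^{-6}$.

  The triples $(I,I',T)$ with these last two properties are covered by $R^C\eta^{-n-d}$ balls of radius $\eta$, while $\Theta$ has $n+d+1$ components. Cubic Hermite interpolation prescribes the 1-jets of $v$ at $I$ and $I'$ with a loss $R^C$. Summing~\eqref{equ:net} over $m$, $m'$ and $F$, we find that the exceptional set has measure at most $R^{C-\tau/2}$. For large $\tau$, the Borel-Cantelli lemma gives (N3).
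\end{proof}

\subsection{The cohomological equation}\label{sec:cohom}

From now on $B$ is non-degenerate, and we fix a margin $a>0$. Division by $k\cdot\omega$ with $|k|\leq K$ creates details at a scale much finer than $1/K$. We therefore measure derivatives along and across the tori differently.

Fix finitely many vector fields $V_l$ that span the tangent spaces near $M$. For $K\geq1$, let $N=K^{\tau+2}$ and
\[
  \norm{f}_{s,K}=\sum_{W}\sup_M|Wf|,
\]
where $W$ runs over the words of length at most $s$ in the letters $K^{-1}Y_j$ and $N^{-1}V_l$. This norm is non-increasing in $K$. It obeys the Leibniz estimate uniformly in $K$, and $\norm f_{C^s(M)}\leq C_sN^s\norm f_{s,K}$.

\begin{lemm}\label{lemm:composition}
  If $u$ is real, smooth and supported in $M$, then
  \[
    \norm{f\circ\phi^1_u}_{s,K}\leq\exp\bigl(C_sN^2\norm u_{s+1,K}\bigr)\norm f_{s,K}.
  \]
\end{lemm}
\begin{proof}
  Write $\ham u=\sum c_lN^{-1}V_l$, with $\norm{c_l}_{s,K}\leq C_sN^2\norm u_{s+1,K}$. The commutator of a letter with $N^{-1}V_l$ is a combination of the $N^{-1}V_{l'}$ whose coefficients are bounded in $C^\infty$. Hence, for a word $W$ of length at most $s$, the operator $[W,\ham u]$ is a combination of such words, with coefficients bounded by $C_sN^2\norm u_{s+1,K}$. The function $f_t=f\circ\phi^t_u$ satisfies $(\partial_t-\ham u)Wf_t=[W,\ham u]f_t$. Integrate along the flow, which preserves $M$, sum over $W$, and apply Gronwall's lemma.
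\end{proof}

\begin{lemm}\label{lemm:cohom}
  Let $K$ be large, and let $h$ be real, smooth and supported in $G^{-1}(B[a])$. There is a real smooth function $u$, supported in $M$, such that
  \[
    \norm u_{l,K}\leq C_lK^C\sup|h|\qquad\text{for all }l\geq0,
  \]
  and such that, for all $s>n$ and $1\leq K'\leq K$,
  \[
    \sup|h-\ham Hu|\leq C_sK^n\Bigl(\max_{|k|\leq K}\sup_{Z_k}|h_k|+(K'/K)^s\norm h_{s,K'}\Bigr).
  \]
\end{lemm}
\begin{proof}
  A standard smoothing operator gives $\tilde h$, supported in $G^{-1}(B[a/2])$, such that for all $l$ and $s$
  \begin{equation}\label{equ:smoothing}
    \|\tilde h\|_{C^l}\leq C_lN^l\sup|h|,\qquad
    \sup|h-\tilde h|\leq C_sN^{-s}\norm h_{C^s}\leq C_s(K'/K)^s\norm h_{s,K'}.
  \end{equation}
  Cover $G^{-1}(B[a/2])$ by balls $B(z_i,1/N)$ with bounded overlap. Let $(\chi_i)$ be a subordinate partition of unity, with $\norm{\chi_i}_{C^l}\leq C_lN^l$. Fix $k$ with $0<|k|\leq K$, and put $q=k\cdot\omega$ and
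  \[
    \mu_i=|q(z_i)|+|dq(z_i)|/N\geq cK^{-\tau}/N.
  \]
  Use normal coordinates $y$ at $z_i$, dilated by $N$. Then $q/\mu_i=\ell_0+\ell\cdot y+e(y)$, where $|\ell_0|+|\ell|=1$. On $|y|\leq20$ we have $\norm e_{C^l}\leq C_lK/(N^2\mu_i)\leq C_l/K$.

  If $|\ell|\leq1/4$, then $|q/\mu_i|\geq1/4$ on the unit ball, and we divide $\tilde h_k$ by $q$. Otherwise, the derivative of $q/\mu_i$ in the direction of $\ell$ is at least $1/5$. Projection in this direction then defines a map $\pi$ from the unit ball to $Z_k$, bounded in every $C^l$, and we divide $\tilde h_k-\tilde h_k\circ\pi$ by $q$ using Taylor's formula. In both cases, back in the original coordinates, we have $\tilde h_k=qv_i+r_i$ on $B(z_i,1/N)$, with
  \[
    \norm{v_i}_{C^l}\leq C_lK^\tau N^{l+1}\sup|h|,\qquad |r_i|\leq\sup_{Z_k}|\tilde h_k|.
  \]
  Let $u^{(k)}=-i(\sum\chi_jv_j)_k$. As $q$ is invariant, $\ham Hu^{(k)}=\tilde h_k-(\sum\chi_jr_j)_k$.

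  Define $u$ to be the real part of $\sum_{0<|k|\leq K}u^{(k)}$. Commuting the letters $K^{-1}Y_j$ to the right of a word, and using $Y_ju^{(k)}=ik_ju^{(k)}$, we get the first estimate. The second follows from~\eqref{equ:smoothing}, from $Z_0=M$, and from the bound $|h_k|\leq C_s(K'/|k|)^s\norm h_{s,K'}$, summed over $|k|>K$.
\end{proof}

\section{The Quantum Rigidity Problem}\label{sec:quantum}

\subsection{Isospectral operators and their traces}

By an \emph{operator} we mean a selfadjoint $\h$-pseudodifferential operator on half-densities on $X$, defined for all small $\h>0$, in the usual classes~\cite[Section 3.1]{DHV}. Its symbol has an expansion in integer powers of $\h$, and is elliptic at infinity for an order function that tends to infinity. We fix an operator $\hat H$ with principal symbol $H$ and vanishing subprincipal symbol. The letter $P$ denotes an operator with principal symbol $p$ and arbitrary lower order terms.

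\begin{defi}
  We say that $P$ is \emph{isospectral to $\hat H$ in $\cE$} if, for small $\h$, there is a bijection from a set of eigenvalues of $P$ to a set of eigenvalues of $\hat H$ that moves them by $o(\h^{(n+1)/2})$, uniformly. Eigenvalues are counted with multiplicity, and each set must contain all the eigenvalues in $\cE$ of its operator.
\end{defi}

We shall use three classical facts.
\begin{itemize}
\item[(F1)] Near the regular interval $\cE$, any interval of length $\h$ contains $O(\h^{1-n})$ eigenvalues of $\hat H$. For $\chi\in C_0^\infty(\RM)$, the operator $\chi(P)$ is pseudodifferential, with principal symbol $\chi(p)$ and compact microsupport~\cite{DS}.
\item[(F2)] Let $Q$ be pseudodifferential with compact microsupport, and $\gamma\in C^\infty_0(0,\infty)$. Modulo $O(\h^\infty)$, the quantity
  \[
    \Gamma_{P,Q}(\h):=\int\gamma(t)\Tr\bigl(e^{it(E-P)/\h}Q\bigr)dt
  \]
  is a finite sum of integrals $\h^{-d}\int e^{i\Phi(y)/\h}A(y;\h)dy$, with compactly supported classical amplitudes. A critical point of $\Phi$ on the support of $A$ corresponds to a closed orbit of $p$ of energy $E$, with period in $\operatorname{supp}\gamma$, that meets the microsupport of $Q$. The critical value is the action of this orbit. This is the Fourier integral representation of the propagator, and needs no hypothesis on closed orbits~\cite{meinrenken}.
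\item[(F3)] Consider an action-angle domain on which $\xi\,dx-I\,d\theta$ is exact. The chart is quantized by a microlocally unitary Fourier integral operator, defined on the Hilbert space spanned by the functions $e_\eta=e^{i\theta\cdot\eta/\h}$, $\eta\in\h(\ZM^n+\vartheta)$. It can be chosen so that conjugation preserves principal and subprincipal symbols~\cite{CdV77,HS,popov}.
\end{itemize}

\begin{lemm}\label{lemm:traces}
  If $P$ is isospectral to $\hat H$ in $\cE$ and $\chi$ is supported in the interior of $\cE$, then
  \[
    \Gamma_{P,\chi(P)}-\Gamma_{\hat H,\chi(\hat H)}=o(\h^{(1-n)/2}).
  \]
\end{lemm}
\begin{proof}
  Each term is the sum, over the eigenvalues $\lambda$, of $\chi(\lambda)\hat\gamma((\lambda-E)/\h)$. The derivative of this function is $O(\h^{-1}(1+|\lambda-E|/\h)^{-2})$. By (F1), the difference is $o(\h^{(n+1)/2})\,\h^{-1}\h^{1-n}$.
\end{proof}

Fix a relatively compact open neighborhood $\cU$ of $H^{-1}(\cE)$. We call $P$ \emph{admissible} if it is isospectral to $\hat H$ in $\cE$ and $p^{-1}(\cE)\subset\cU$. Let $u$ be real, smooth and supported in $M$. By Egorov's theorem, conjugating an admissible operator by $e^{i\Op(u)/\h}$ gives an admissible operator with principal symbol $p\circ\phi^1_u$.

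For a rectangle $B_*\subset B$, we measure the perturbation by
\[
  d_{B_*}(p)=\sup\bigl\{|\nabla^j(p-H)(z)|;\ j\leq4,\ G(z)\in B_*\text{ or }G_p(z)\in B_*\bigr\}.
\]

\subsection{The contribution of a periodic torus}

The next proposition is the only place where the spectrum is used. Its constants do not depend on $P$.

\begin{prop}\label{prop:torus}
  There is $C_0$ such that the following holds for all large $R$. Let $P$ be admissible, and let $d_{B_*}(p)\leq\ep\leq R^{-C_0}$, with $\ep>0$. If $(\Lambda,T)$ is an $R$-torus with $G(\Lambda)\in B_*[1/R]$, then
  \[
    \Bigl|\int_0^T(p-H)(\phi^t_H(z))\,dt\Bigr|\leq R^{C_0}\ep^{1+1/n}\qquad\text{for all }z\in\Lambda.
  \]
\end{prop}
\begin{proof}
  Write $f=p-H$ and $G(\Lambda)=(E,S/T)$, so that $S$ is the action of the orbits of period $T$ on $\Lambda$. The constant $C_0$ is chosen last, so that every quantity $\ep R^C$ below is small.

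  \medskip\noindent\textbf{(a) The twins.} Let $\Lambda_1=\Lambda,\Lambda_2,\dots$ be the twins of $\Lambda$, with actions $I^i$ and vectors $m_i=T\omega(\Lambda_i)/2\pi$. By (N1), nearby twins have different frequencies, which then differ by at least $2\pi/R$. So nearby twins are at least $c/R$ apart in action, and there are at most $CR^n$ twins. Put $\rho=R^{-5/2}$. The action-angle domains $\Omega_i=\TM^n\times\{|I-I^i|<\rho\}$ are disjoint and lie in $G^{-1}(B_*)\setminus\cS$. In their coordinates, $\norm f_{C^4}\leq\ep R^C$.

  \medskip\noindent\textbf{(b) Location of the closed orbits.} Consider any closed orbit of $p$ in $T^*X$ with energy $E$, action $S$, and period $t_0$ such that $|t_0-T|\leq\ep$. By the mean value theorem, it contains a point $z$ where $\alpha(\ham p)=S/t_0$. Then $G_p(z)=G(\Lambda)+O(\ep)$ lies in $B_*$. By the definition of $d_{B_*}$, we also have $G(z)=G(\Lambda)+O(\ep)$.

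  In $G^{-1}(B_*)$ we have $\ham pG=\ham fG=O(\ep)$, so the whole orbit remains in this set. By~\eqref{equ:flow}, the curve $\phi_H^{-t}\phi^t_p(z)$ has speed $O(\ep R)$ for $0\leq t\leq t_0$. Applying $\phi_H^t$, we get $\dist(\phi^t_p(z),\phi^t_H(z))\leq C\ep R^3$. In particular, $\dist(\phi^T_H(z),z)\leq C\ep R^3$.

  By (N3), the point $z$ is within $R^{-3}$ of some $\Lambda_i$. The orbit is therefore contained in the part $\{|I-I^i|<\rho/4\}$ of $\Omega_i$. The same argument applies to the closed orbits of $H$.

  \medskip\noindent\textbf{(c) Isolating the action $S$.} All cutoffs take values in $[0,1]$. Choose $\gamma$ supported in $|t-T|\leq\ep$, with $\gamma(T)=1$. Choose $\chi$ as in Lemma~\ref{lemm:traces}, with $\chi(E)=1$. Fix $\varrho\in C_0^\infty(1,2)$ of integral one. For a function $\Gamma(\h)$, set
  \[
    \mathcal M(\Gamma)=\lim_{\lambda\to\infty}\int\varrho(s)\Bigl[(2\pi\h)^{\frac{n-1}2}e^{-iS/\h}\,\Gamma(\h)\Bigr]_{\h=1/(\lambda s)}ds,
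  \]
  where terms that are $o(\h^{(1-n)/2})$ are discarded. The data $P$, $\ep$ and $R$ are fixed in this limit, so no uniformity of the semiclassical remainders is needed.

  Let $\chi_i$ be equal to $1$ for $|I-I^i|\leq\rho/4$ and supported in $|I-I^i|<\rho/2$. Write $\chi(P)=Q_\infty+\sum Q_i$, with $Q_i=\chi(P)\Op(\chi_i)$. By (F2), the average of $\Gamma_{P,Q_\infty}$ is a sum of oscillatory integrals with large parameter $\lambda$ and phases $s(\Phi(y)-S)$. By (b), these phases have no critical point in $(s,y)$. Hence
  \begin{equation}\label{equ:localized}
    \mathcal M(\Gamma_{P,\chi(P)})=\sum_i\mathcal M(\Gamma_{P,Q_i}),
  \end{equation}
  provided the limits on the right exist. We now compute them.

  \medskip\noindent\textbf{(d) The propagator.} We use (F3) to work in $\Omega_i$. The map $\phi^{-t}_H\phi^t_p$ is the flow of the time-dependent Hamiltonian $f\circ\phi^t_H$, whose $C^4$ norm is at most $\ep R^C$ for $0\leq t\leq T+1$. This map is thus $\ep R^C$-close to the identity in $C^3$. For $|\eta-I^i|\leq3\rho/4$, the trajectory issued from $(\theta_0,\eta)$ stays in $\Omega_i$, and $\theta_0\mapsto\theta(t)$ is a diffeomorphism whose differential is $\mathrm{Id}+O(\ep R^C)$. There are no caustics, so the WKB method gives
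  \[
    e^{-itP/\h}Q_ie_\eta=e^{i(\theta\cdot\eta-tg(\eta)+w(t,\theta,\eta))/\h}A(t,\theta,\eta;\h)+O(\h^\infty).
  \]
  Here $A$ is classical and supported in $|\eta-I^i|\leq\rho/2$. The function $w$ is periodic in $\theta$, vanishes at $t=0$, and solves
  \[
    \partial_tw+g(\eta+\partial_\theta w)-g(\eta)+f(\theta,\eta+\partial_\theta w)=0.
  \]
  Along the trajectory we have $\partial_tw=-f(\theta_0,\eta)$, $\partial_\theta w=I(t)-\eta$, and $\partial_\eta w=\theta_0+t\omega(\eta)-\theta(t)$. It follows that $\norm w_{C^2}\leq\ep R^C$. The equation then reads $(\partial_t+\omega(\eta)\cdot\partial_\theta)w=-f(\theta,\eta)+O(\ep^2R^C)$, whence
  \begin{equation}\label{equ:w}
    w(T,\theta,I^i)=-\int_0^Tf(\theta-t\omega(I^i),I^i)\,dt+O(\ep^2R^C).
  \end{equation}
  The subprincipal symbol of $P$ is real, so it only affects the argument of the leading amplitude $A_0$. By the transport equation,
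  \[
    |A_0|\leq|\det(\partial\theta(t)/\partial\theta_0)|^{-1/2}\leq1+\ep R^C.
  \]

  \medskip\noindent\textbf{(e) Stationary phase.} Take the trace in the basis $(e_\eta)$ and apply Poisson summation. Modulo $O(\h^\infty)$,
  \[
    \Gamma_{P,Q_i}=(2\pi\h)^{-n}\sum_{m\in\ZM^n}e^{-2i\pi m\cdot\vartheta}\iiint e^{i\Phi_m/\h}\,\gamma A\,dt\,d\eta\,d\theta,
  \]
  where $\Phi_m=t(E-g(\eta))+2\pi m\cdot\eta+w$. On the support, $|t\omega(\eta)-2\pi m_i|\leq CR\rho$. Integration by parts in $\eta$ shows that the terms with $m\neq m_i$ add up to $O(\h^\infty)$.

  As a function of $(\eta,t)$, the phase $\Phi_{m_i}-w$ has a critical point at $(I^i,T)$, with critical value $S$. Its Hessian there is $-\Delta\,\cD(\Lambda_i)\,\Delta$, where $\Delta=\operatorname{diag}(T^{1/2}\mathrm{Id}_n,T^{-1/2})$. The inverse of this matrix is $O(R)$. On the convex set $\{|\eta-I^i|\leq3\rho/4,\ |t-T|\leq\rho\}$, the Hessian of $\Phi_{m_i}$ differs from it by $O(R\rho)=o(1/R)$.

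  For each $\theta$, the phase $\Phi_{m_i}$ therefore has exactly one critical point $(\eta,t)$ in this set. It is non-degenerate and lies within $\ep R^C$ of $(I^i,T)$. The critical value $\psi_i(\theta)$ satisfies
  \begin{equation}\label{equ:psi}
    \psi_i(\theta)=S+w(T,\theta,I^i)+O(\ep^2R^C),\qquad|\nabla\psi_i|\leq\ep R^C.
  \end{equation}
  Stationary phase in these $n+1$ variables yields
  \[
    \Gamma_{P,Q_i}=(2\pi\h)^{\frac{1-n}2}\Bigl(\int_{\TM^n}e^{i\psi_i(\theta)/\h}b_i(\theta)\,d\theta+O(\h)\Bigr),\qquad|b_i|\leq(1+\ep R^C)\beta_i,
  \]
  where $\beta_i=|T^{n-1}\det\cD(\Lambda_i)|^{-1/2}$. The Riemann-Lebesgue lemma and dominated convergence give
  \begin{equation}\label{equ:atom}
    \mathcal M(\Gamma_{P,Q_i})=\int_{\{\psi_i=S\}}b_i(\theta)\,d\theta.
  \end{equation}

  \medskip\noindent\textbf{(f) Comparison.} The same computation for $\hat H$ gives $w=0$, $\psi_i\equiv S$, and $b_i\equiv\nu(\Lambda_i,T)\beta_i$. Twins have equal phases. Combining Lemma~\ref{lemm:traces}, \eqref{equ:localized} and~\eqref{equ:atom}, we obtain
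  \[
    (2\pi)^n\sum_i\beta_i\leq(1+\ep R^C)\sum_i\beta_i\operatorname{meas}\{\psi_i=S\}.
  \]
  The ratios $\beta_i/\beta_1$ are bounded, and there are at most $CR^n$ terms. Therefore $\operatorname{meas}\{\psi_1\neq S\}\leq\ep R^C$, and every point of $\TM^n$ is within $\ep^{1/n}R^C$ of $\{\psi_1=S\}$. The gradient bound in~\eqref{equ:psi} then gives $|\psi_1-S|\leq\ep^{1+1/n}R^C$ everywhere. We conclude by~\eqref{equ:psi} and~\eqref{equ:w}.
\end{proof}

\begin{coro}\label{coro:resonant}
  There is $\delta\in(0,1)$ such that the following holds for all small $\ep>0$. If $P$ is admissible and $d_{B_*}(p)\leq\ep$, then
  \[
    |(p-H)_k|\leq\ep^{1+\delta}\quad\text{on }Z_k\cap G^{-1}(B_*[\ep^\delta]),\qquad\text{for all }|k|\leq\ep^{-\delta}.
  \]
\end{coro}
\begin{proof}
  Let $\beta=1/(2nC_0)$, $R=\lceil\ep^{-\beta}\rceil$, and $\delta<\beta/(6\tau+6)$. On a periodic torus contained in $Z_k$, the function $p-H$ and its time average have the same $k$-th Fourier coefficient. Proposition~\ref{prop:torus} bounds this coefficient by $C\ep^{1+1/(2n)}$ on the $R$-tori provided by Lemma~\ref{lemm:dense}. Since $|d(p-H)_k|\leq C\ep$ on $G^{-1}(B_*)$, the bound on the set in question is $C\ep^{1+1/(2n)}+C\ep^{1+\beta/5}\leq\ep^{1+\delta}$.
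\end{proof}

\subsection{The inductive step}

\begin{lemm}\label{lemm:step}
  There is $b\geq1$ with the following property. Let $K'\leq K$ be large, $B_*\subset B[a]$, and $B_+=B_*[5/K']$. Let $P$ be admissible, with $d_{B_*}(p)\leq K^{-2b}$ and $\norm p_{2,K'}\leq K$. Then there is a real smooth $u$, supported in $M$, such that $p_+=p\circ\phi^1_u$ satisfies
  \begin{gather}
    \norm u_{l,K}\leq C_lK^b\ep,\qquad\norm{p_+}_{l,K}\leq e^{C_l/K}\norm p_{l,K'},\label{equ:high}\\
    d_{B_+}(p_+)\leq C_sK^b\bigl(\ep^{1+\delta}+(K'/K)^s(1+\norm p_{s,K'})\bigr).\label{equ:low}
  \end{gather}
  These bounds hold for all $l\geq0$, all $s\geq n+4$, and all positive $\ep\in[d_{B_*}(p),K^{-2b}]$.
\end{lemm}
\begin{proof}
  We take $b\geq1/\delta$ large compared with the exponents $C$ below, which do not depend on $l$ or $s$. Let $f=p-H$. Choose a cutoff $\chi$ at scale $1/K'$, supported in $B_*[1/K']$ and equal to $1$ on $B_*[2/K']$. Put $h=\chi(G)f$. Then $|h|\leq\ep$ and $\norm h_{s,K'}\leq C_s(1+\norm p_{s,K'})$. Since $\chi(G)$ is invariant and $K\leq\ep^{-\delta}$, Corollary~\ref{coro:resonant} gives $|h_k|\leq\ep^{1+\delta}$ on $Z_k$ for $|k|\leq K$.

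  Let $u$ be given by Lemma~\ref{lemm:cohom}. It does not depend on $\ep$, $l$ or $s$, and $\norm u_{l,K}\leq C_lK^C\ep$. Together with Lemma~\ref{lemm:composition}, this proves~\eqref{equ:high}. On $G^{-1}(B_*[2/K'])$, Taylor's formula gives
  \[
    f_+:=p_+-H=(H\circ\phi^1_u-H)+f\circ\phi^1_u=h-\ham Hu+O(K^C\ep^2).
  \]
  So on this set $|f_+|$ is bounded by the right-hand side of~\eqref{equ:low}, with $K^C$ in place of $K^b$. Interpolation on balls of radius $N^{-2}$ gives, at their centers and for $j\leq4$,
  \[
    |\nabla^jf_+|\leq C_sN^8\bigl(\sup|f_+|+N^{-2s}\norm{f_+}_{C^s}\bigr)\leq C_sN^8\bigl(\sup|f_+|+N^{-s}\norm{f_+}_{s,K}\bigr).
  \]
  As $N^{-1}\leq K'/K$, the required bound holds on $G^{-1}(B_*[3/K'])$.

  It remains to see that this set contains $G_{p_+}^{-1}(B_+)$. We have $p_+=p$ outside $M$, and $\norm{p_+-p}_{C^1(M)}\leq C\norm p_{C^2(M)}\norm u_{C^2}\leq K^C\ep$. Thus $G_{p_+}(z)\in B_+$ implies $G_p(z)\in B_*[4/K']$. Then $|G(z)-G_p(z)|\leq C\ep$, and so $G(z)\in B_*[3/K']$.
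\end{proof}

\subsection{The inverse problem for integrability}

We can now prove the main result.

\begin{theo}\label{theo:main}
  Let $\hat H$ be an operator with principal symbol $H$ and vanishing subprincipal symbol. Let $B=\cE\times\cL$ be a non-degenerate toric window for $H$, let $B'$ be a compact subset of its interior, and let $\cU$ be a relatively compact open neighborhood of $H^{-1}(\cE)$. There exist $r\in\mathbb N$ and $\ep_0>0$ with the following property.

  Let $P$ be any operator, isospectral to $\hat H$ in $\cE$, whose principal symbol satisfies
  \[
    p^{-1}(\cE)\subset\cU,\qquad\norm{p-H}_{C^r(\cU)}\leq\ep_0.
  \]
  Then there is a $C^\infty$ symplectomorphism $\Psi$ of $T^*X$, equal to the identity outside $M$, such that
  \[
    p\circ\Psi=H\quad\text{on }G^{-1}(B').
  \]
  In particular, $p$ is completely integrable on the interior of $\Psi(G^{-1}(B'))$. Its action variables are $I\circ\Psi^{-1}$, and it has the same frequencies and rotation numbers as $H$.
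\end{theo}

For a toric energy shell (Lemma~\ref{lemm:windows}, Item 1), the conjugacy holds on all of $H^{-1}(\cE')$, where $\cE'$ is any prescribed compact interval in the interior of $\cE$.

\begin{proof}
  Choose $a$ such that $B'\subset B[2a]$. Let $\kappa=\delta/2$, and let $K_{j+1}=K_j^{1+\kappa}$ for $j\geq-1$. We take $K_{-1}$ so large that $\sum5/K_j\leq\min(a,1)$. Set $B_0=B[a]$ and $B_{j+1}=B_j[5/K_{j-1}]$. All these rectangles contain $B'$.

  Put $x_0=(b+3)/\kappa\geq2b$. For $x\geq x_0$, choose an integer $s(x)\geq n+4$ with $s(x)\kappa/(1+\kappa)\geq x(1+\delta)$. We take $r=s(x_0)$ and $\ep_0=K_0^{-x_0}$.

  Starting from $p_0=p$, apply Lemma~\ref{lemm:step} with $(K',K)=(K_{j-1},K_j)$ and $B_*=B_j$, as long as its hypotheses hold. This defines $u_j$ and $p_{j+1}=p_j\circ\phi^1_{u_j}$. Each $p_j$ is the principal symbol of an admissible operator. Write $d_j=d_{B_j}(p_j)$. By~\eqref{equ:high},
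  \begin{equation}\label{equ:bounded}
    \norm{p_j}_{s,K_{j-1}}\leq C_s\norm p_{C^s(M)}\qquad\text{for all }s,
  \end{equation}
  with $C_s$ independent of $j$ and of $K_{-1}$.

  Suppose that $d_j\leq K_j^{-x}$ for some $x\geq x_0$. Apply~\eqref{equ:low} with $\ep=K_j^{-x}$ and $s=s(x)$. Since $x(1+\delta)-b\geq(1+\kappa)(x+1)+1$, we get
  \begin{equation}\label{equ:recurrence}
    d_{j+1}\leq C_{s(x)}\bigl(1+\norm p_{C^{s(x)}(M)}\bigr)\,K_j^{-1}\,K_{j+1}^{-x-1}.
  \end{equation}

  We first take $x=x_0$. The norm $\norm p_{C^r(M)}$ is bounded in terms of $H$, and $d_0\leq K_0^{-x_0}$. If $K_{-1}$ is large enough, independently of $P$, then~\eqref{equ:bounded} and~\eqref{equ:recurrence} show by induction that $\norm{p_j}_{2,K_{j-1}}\leq K_j$ and $d_j\leq K_j^{-x_0}$ for all $j$. So the construction never stops.

  Next we use the smoothness of $p$. If $d_j\leq K_j^{-x}$ for all large $j$, then~\eqref{equ:recurrence} gives $d_j\leq K_j^{-x-1}$ for all large $j$. Hence $d_j$ decays faster than every power of $K_j$. By~\eqref{equ:high}, the series $\sum_j\norm{u_j}_{C^l}$ converges for every $l$.

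  The maps $\phi^1_{u_0}\circ\dots\circ\phi^1_{u_j}$ and their inverses therefore converge in $C^\infty$. The limit $\Psi$ is a symplectomorphism, equal to the identity outside $M$. On $G^{-1}(B')$ we have $p\circ\Psi=\lim p_j=H$.
\end{proof}

\subsection{Two degrees of freedom}

In this section, a \emph{nearby} operator is one whose principal symbol satisfies the closeness hypothesis of Theorem~\ref{theo:main}. When $n=2$, the energy and the mean action can serve as coordinates on the space of tori, and the arithmetic conditions disappear.

\begin{coro}\label{coro:two}
  Let $H$ be completely integrable with $n=2$, and let $\Lambda$ be a Liouville torus in a regular energy level. Assume that $\det\cD(\Lambda)\neq0$ and that $I\mapsto(g(I),I\cdot\omega)$ is a local diffeomorphism at $\Lambda$. Assume also that no invariant probability measure on another leaf of this level has the same mean action as $\Lambda$. Then the principal symbol of every nearby operator, isospectral to $\hat H$ in a fixed interval around $H(\Lambda)$, is conjugate to $H$ on a fixed neighborhood of $\Lambda$.
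\end{coro}
\begin{proof}
  Lemma~\ref{lemm:windows} gives a toric window for which $M$ is a small neighborhood of $\Lambda$. The action is free, so (N1) implies (N2). The distance between two tori of $M$ is bounded by a constant times the distance between their values of $G$. This gives (N3).
\end{proof}

The other leaves may have any singularities. For instance, the levels of $H=\xi_1^2+x_1^4-x_1^2+\xi_2^2+x_2^2$ contain separatrices. Write $g=g_1(I_1)+2I_2$ for large $I_1$. There $g_1''>0$, and $I\cdot\omega-g=I_1g_1'-g_1$ increases to infinity. So the corollary applies to every Liouville torus with $I_1$ large. If several tori of a level share the same mean action, one can use Lemma~\ref{lemm:windows} and Proposition~\ref{prop:generic} instead.

We next treat whole energy shells of the spherical pendulum, the running example of~\cite{DHV}.

\begin{coro}\label{coro:pendulum}
  Let $\hat H=-\frac{\h^2}2\Delta+x_3$ on the unit sphere of $\RM^3$. There is $E_*>-1$ such that every compact interval $\cE\subset(-1,E_*)$ defines a non-degenerate toric shell. Hence every nearby operator whose eigenvalues in $\cE$ are those of $\hat H$ modulo $o(\h^{3/2})$ has a principal symbol conjugate to $H$ on a slightly smaller shell.
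\end{coro}
\begin{proof}
  The lowest point is an elliptic-elliptic singularity, so the system is toric near it~\cite{eliasson}. Write $A=I_1+I_2$, and let $L=I_1-I_2$ be the angular momentum. By reflection symmetry, $g$ is a smooth function of $(A,L^2)$, and
  \[
    g=-1+A-\tfrac1{16}A^2+\tfrac3{16}L^2+O(|A|^3+|L|^3).
  \]
  The two quadratic coefficients are fixed by the frequencies $1-A/8+O(A^2)$ of the planar motion ($L=0$) and $1+A/4+O(A^2)$ of the conical motion ($L=A$).

  In these coordinates $\det\cD=-3/8$ at the origin, which gives (N1). The rotation number $w=\partial_Lg/\partial_Ag=\frac38L+\cdots$ has non-zero differential in action space, and also along the walls $L=\pm A$. Hence $dw\neq0$ on the shell, which gives (N2).

  Finally, the Jacobian of $G$ with respect to $(A,L^2)$ is $3/16$ at the origin. So a point $z$ as in (N3) is within $CR^{-\tau/4}$ of $\Lambda$ or of its mirror image, which is a twin.
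\end{proof}

Last, consider a smooth metric of revolution on $S^2$ whose parallels have a single critical length, at a non-degenerate maximum normalized to be $2\pi$. Then $H=|\xi|^2$ is toric outside the zero section~\cite{CdV80,Z98}. The action $I_1$ is the Clairaut integral, and the level $H=1$ is a graph $I_2=F(I_1)$, where $F$ is smooth and even on $[-1,1]$.

\begin{coro}\label{coro:revolution}
  Assume that $F''$ does not vanish and that $F'(1)$ is Diophantine. Assume that, for some $\tau_0$ and all large $R$, the lengths of two closed geodesics shorter than $R$ differ by at least $R^{-\tau_0}$, unless they are equal and the Clairaut integrals agree up to sign. Then every $C^r$-close smooth metric on $S^2$ with the same Laplace spectrum has a geodesic flow that is $C^\infty$ conjugate to the given one, and so is completely integrable.
\end{coro}
\begin{proof}
  We apply Theorem~\ref{theo:main} to the operators $-\h^2\Delta$, on a shell around $H=1$. Condition (N1) means that $F''\neq0$.

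  Let $y=I_1/\sqrt H$, so that $|dy|\geq c(1-|y|)^{1/2}$. Up to a non-vanishing factor, $k\cdot\omega=k_2-k_1F'(y)$. Suppose $|k\cdot\omega|+|d(k\cdot\omega)|\leq\eta$, with $\eta$ small. Then $k_1\neq0$ and $|k_1|(1-|y|)^{1/2}\leq C\eta$. Hence $|k_2\pm k_1F'(1)|\leq C\eta$ for one choice of sign, and (N2) follows.

  Let $z$ be as in (N3), with $R^{-\tau}=\eta^2$ and $\tau$ large. If $z$ were within $\eta$ of $\cS$, then $T$ would be within $CR\eta$ of a period of the equator, contrary to the hypothesis on lengths. Therefore $T\omega(z)=2\pi m'+O(\eta)$ for some $m'\in\ZM^2$. The slope of $m'$ is at distance at least $R^{-C}$ from $\pm F'(1)$. Since $F''\neq0$, there is then a periodic torus of class $m'$ and energy $H(\Lambda)$, whose actions are within $C\eta$ of $I(z)$ and whose period is within $CR\eta$ of $T$. By the hypothesis on lengths, it is $(\Lambda,T)$ or its mirror image.
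\end{proof}

\begin{rema}
  An explicit example is the metric $(1+t\sin^2u)^2du^2+\sin^2u\,d\varphi^2$, where $t>0$ is algebraic of degree at least three. The action integral gives $F(y)=1+\frac t2(1-y^2)$. The lengths of closed geodesics, divided by $2\pi$, are the positive integers and the numbers
  \[
    m_2\Bigl(1+\frac t2\Bigr)+\frac{m_1^2}{2tm_2},\qquad|m_1|<tm_2.
  \]
  After multiplication by $t$, their differences are rational polynomials in $t$ of degree at most two. Liouville's inequality gives the required separation.
\end{rema}

\begin{rema}
  Theorem~\ref{theo:main} is local, and it yields a symplectic conjugacy, not an isometry. It does not cover Laplacians whose geodesic flow has separatrices, such as the Liouville tori of~\cite{HKLV}. For a Laplacian the mean action equals $2H$, so it cannot separate the tori from the singular leaves. That case seems to require a version of Lemma~\ref{lemm:cohom} near hyperbolic singularities. The non-selfadjoint problem raised in~\cite{DHV} is not addressed here.
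\end{rema}

\begin{thebibliography}{99}

\bibitem{BT} M.~V. Berry and M.~Tabor. Closed orbits and the regular bound spectrum. \emph{Proc. Roy. Soc. London A} 349, 1976.

\bibitem{CPV} L.~Charles, \'A.~Pelayo and S.~V\~u Ng\d{o}c. Isospectrality for quantum toric integrable systems. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46, 2013.

\bibitem{CdV77} Y.~Colin de Verdi\`ere. Quasi-modes sur les vari\'et\'es riemanniennes. \emph{Invent. Math.} 43, 1977.

\bibitem{CdV80} Y.~Colin de Verdi\`ere. Spectre conjoint d'op\'erateurs pseudo-diff\'erentiels qui commutent II. \emph{Math. Z.} 171, 1980.

\bibitem{DHV} M.~Dauge, M.~Hall and S.~V\~u Ng\d{o}c. Asymptotic lattices, good labellings, and the rotation number for quantum integrable systems. arXiv:1904.10668.

\bibitem{dLS} R.~de la Llave and M.~Saprykina. Convergence of the Birkhoff normal form sometimes implies convergence of a normalizing transformation. \emph{Ergodic Theory Dynam. Systems} 42, 2022.

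\bibitem{delzant} T.~Delzant. Hamiltoniens p\'eriodiques et images convexes de l'application moment. \emph{Bull. Soc. Math. France} 116, 1988.

\bibitem{DS} M.~Dimassi and J.~Sj\"ostrand. \emph{Spectral asymptotics in the semi-classical limit}. Cambridge University Press, 1999.

\bibitem{eliasson} L.~H. Eliasson. Normal forms for Hamiltonian systems with Poisson commuting integrals, elliptic case. \emph{Comment. Math. Helv.} 65, 1990.

\bibitem{GL} C.~Guillarmou and T.~Lefeuvre. The marked length spectrum of Anosov manifolds. \emph{Ann. of Math.} 190, 2019.

\bibitem{HKLV} J.~Henheik, V.~Kaloshin, Y.~Li and A.~Vig. Spectral rigidity of two-dimensional Liouville tori. arXiv:2511.10398.

\bibitem{HZ} H.~Hezari and S.~Zelditch. One can hear the shape of ellipses of small eccentricity. \emph{Ann. of Math.} 196, 2022.

\bibitem{HS} M.~Hitrik and J.~Sj\"ostrand. Non-selfadjoint perturbations of selfadjoint operators in 2 dimensions I. \emph{Ann. Henri Poincar\'e} 5, 2004.

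\bibitem{HSV} M.~Hitrik, J.~Sj\"ostrand and S.~V\~u Ng\d{o}c. Diophantine tori and spectral asymptotics for nonselfadjoint operators. \emph{Amer. J. Math.} 129, 2007.

\bibitem{koval} I.~Koval. Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse. arXiv:2111.12171.

\bibitem{LV} Y.~Le Floch and S.~V\~u Ng\d{o}c. The inverse spectral problem for quantum semitoric systems. arXiv:2104.06704.

\bibitem{meinrenken} E.~Meinrenken. Semiclassical principal symbols and Gutzwiller's trace formula. \emph{Rep. Math. Phys.} 31, 1992.

\bibitem{popov} G.~Popov. Invariant tori, effective stability, and quasimodes with exponentially small error terms II. \emph{Ann. Henri Poincar\'e} 1, 2000.

\bibitem{PT} G.~Popov and P.~Topalov. From KAM tori to isospectral invariants and spectral rigidity of billiard tables. arXiv:1602.03155.

\bibitem{schueth} D.~Schueth. Integrability of geodesic flows and isospectrality of Riemannian manifolds. \emph{Math. Z.} 260, 2008.

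\bibitem{Z98} S.~Zelditch. The inverse spectral problem for surfaces of revolution. \emph{J. Differential Geom.} 49, 1998.

\bibitem{Z04} S.~Zelditch. Survey of the inverse spectral problem. arXiv:math/0402356.

\end{thebibliography}

\end{document}
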